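\documentclass[oneside]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem*{namedtheorem}{\theoremname}
\newcommand{\theoremname}{}
\newenvironment{named}[1]{\renewcommand{\theoremname}{#1}\begin{namedtheorem}}{\end{namedtheorem}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\calT}{\mathcal{T}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\AEXP}{\mathrm{AEXP(poly)}}

\title{Deciding first-order statements about curves in surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the first-order theory of the curve graph of a compact orientable surface is decidable. The algorithm also accepts formulas that mention bounded intersection numbers, and formulas with parameters, given as normal curves. We determine the exact complexity of the problem on every surface of complexity at least two. It is complete for alternating exponential time with polynomially many alternations, and for formulas with $j$ blocks of quantifiers it is complete for the $j$th level of the polynomial hierarchy. In particular, on a fixed surface, recognising induced subgraphs of the curve graph and bounding distances in the pants graph both lie in NP. The main step is a bound on the weight of the smallest solution of a formula. We obtain this from the parallelity bundles that Lackenby used to normalise curves quickly.
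\end{abstract}
\maketitle

\section{Introduction}
\label{Sec:Intro}

The curve graph $\calC(S)$ is one of the main tools for studying a surface $S$ and its mapping class group. Its vertices are the isotopy classes of essential non-peripheral simple closed curves, which we simply call \emph{curves}. Two are joined by an edge when they have disjoint representatives. Many natural questions about $\calC(S)$ are \emph{first-order}: they are built from adjacency and equality using Boolean connectives and quantifiers over curves. One might ask whether a given finite graph is an induced subgraph, whether two given curves are joined by a unique geodesic of length $5$, or whether every geodesic of length $7$ lies in an isometrically embedded cycle of length $20$. The graph is not locally finite, so not even one quantifier can be checked by exhaustive search. Our main result is that a single algorithm nevertheless answers all such questions.

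\begin{theorem}[{\sc First-order theory of the curve graph}]
\label{Thm:Decide}
Let $S$ be a compact connected orientable surface with $\chi(S)<0$ and $\xi(S)\geq 1$, and let $q\geq 0$. There is an algorithm that, given a formula $\theta(x_1,\dots,x_k)$ of $\calL_q$ and curves $a_1,\dots,a_k$, determines whether $\theta(a_1,\dots,a_k)$ is true. In particular, the first-order theory of $\calC(S)$ is decidable.
\end{theorem}

Here $\xi(S)=3g-3+p$, where $g$ is the genus and $p$ is the number of boundary components. The language $\calL_q$ has atomic formulas $x=y$ and $i(x,y)=j$ for $0\leq j\leq q$, where $i$ denotes geometric intersection number. Its connectives are $\neg$, $\wedge$ and $\vee$. Thus $\calL_0$ is the language of the curve graph. Curves are given by their normal coordinates, in binary, with respect to a fixed triangulation $\calT$. The \emph{weight} $w(x)$ of a curve $x$ is the least number of times that a normal representative meets the edges of $\calT$. Throughout the paper, $S$ and $q$ are fixed, and we make no claim about how our constants depend on them.

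We can also say exactly how hard the problem is. Recall that $\AEXP$ is the class of problems solved by an alternating Turing machine in time $2^{\mathrm{poly}}$ with polynomially many alternations. It contains NEXP and is contained in EXPSPACE.

\begin{theorem}[{\sc Complexity of the theory}]
\label{Thm:Complexity}
Consider the problem in Theorem \ref{Thm:Decide}.
\begin{enumerate}
\item It lies in $\AEXP$. When $\xi(S)\geq 2$, it is complete for this class under polynomial-time reductions, even for sentences of $\calL_0$.
\item For each $j\geq 1$, its restriction to prenex formulas with $j$ blocks of quantifiers, the first being existential, is complete for the level $\Sigma_j^{\mathrm{P}}$ of the polynomial hierarchy.
\end{enumerate}
\end{theorem}

The upper bounds come from the following geometric statement. If $\theta$ is a prenex formula whose blocks contain $m_1,\dots,m_j$ quantifiers, we define its \emph{reach} to be $D(\theta)=(m_1+1)\cdots(m_j+1)$. A quantifier-free formula has reach $1$.

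\begin{theorem}[{\sc Light solutions}]
\label{Thm:Light}
There is a constant $C$ with the following property. Let $\theta(\bar a,\bar x)$ be a prenex formula of $\calL_q$ with $s$ free variables and reach $D$. Fix curves $\bar a$ of weight at most $W$, where $W\geq 1$. If $\theta(\bar a,\bar x)$ holds for some tuple of curves $\bar x$, then it holds for one whose entries have weight at most $W\cdot 2^{C(sD)^{\xi(S)+4}}$.
\end{theorem}

These results also apply to other graphs that can be described in terms of curves. We record two consequences.

\begin{corollary}
\label{Cor:NP}
For a fixed surface $S$, the following problems lie in NP:
\begin{enumerate}
\item deciding whether a finite graph is an induced subgraph of $\calC(S)$;
\item deciding whether two pants decompositions, given by the normal coordinates of their curves, have distance at most $k$ in the pants graph, where $k$ is given in unary.
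\end{enumerate}
Moreover, the first-order theory of the pants graph is decidable.
\end{corollary}

\subsection{Comparison with previous work}
Leasure \cite{Leasure} and Shackleton \cite{Shackleton} showed that distance in $\calC(S)$ is computable, and Bell and Webb \cite{BellWebb} computed it in polynomial time on a fixed surface. Irmer \cite{Irmer} established finiteness properties for certain geodesics in the pants graph.

The closest earlier algorithm is due to Aougab, Biringer and Gaster \cite{ABG}. They decide whether a finite graph is an induced subgraph of $\calC(S)$, which amounts to deciding existential sentences. They sort the curves of a realisation into widely separated clusters, and move the clusters independently by mapping classes. We borrow this idea. Their bound on intersection numbers is an unspecified computable function, obtained from a formula of Masur--Minsky type. Their algorithm takes the surface as part of its input, which ours does not. On the other hand, it does not treat alternating quantifiers, and it comes with no complexity bound.

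The model theory of $\calC(S)$ was developed by Disarlo, Koberda and de la Nuez Gonz\'alez \cite{DKN}. Using subsurface projections, they proved that the theory is $\omega$-stable and has a relative form of quantifier elimination. Mohammadi Khangheshlaghi and Tent \cite{MT} axiomatised the theory of the Farey graph. These works lead naturally to the question of whether the theory of $\calC(S)$ is decidable. We know of no earlier answer for any surface with $\xi(S)\geq 2$, and of no earlier determination of its complexity.

Our main geometric tool comes from Lackenby's algorithms for curves in surfaces \cite{Lackenby}. These exploit the fact that the complement of a normal curve, however heavy, consists of a bounded number of small cells and a bounded number of strips, the components of its parallelity bundle. Lackenby moves a curve across whole strips at once, and measures progress by a bounded topological quantity instead of by weight. We do the same, but our moves are mapping classes and not isotopies. Since there are few strips, there is a wide range of scales containing the length of none of them. Cutting along everything below this range leads to a subsurface in which a whole family of curves can be shortened together. Our measure of progress is the complexity of this subsurface. We also use the algorithms of \cite{Lackenby} to evaluate atomic formulas.

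The logical arguments are standard in form. Lemma \ref{Lem:Reglue} is a version of Gaifman's locality argument \cite{Gaifman}, relative to a subsurface. The passage from bounded solutions to a decision procedure is the method of Ferrante and Rackoff \cite{FR}.

\subsection{Structure of the paper}
In Section \ref{Sec:Regions}, we introduce the subsurfaces that we will use. In Section \ref{Sec:Bundle}, we examine the parallelity bundle of a curve. Section \ref{Sec:Filled} contains the central argument, which finds a subsurface filled by long arcs of a given family of curves. In Section \ref{Sec:Reglue}, we show that regluing along such a subsurface shortens the curves without affecting the truth of a formula, and we deduce Theorem \ref{Thm:Light}. The algorithm is given in Section \ref{Sec:Algorithm}, and the lower bounds are proved in Section \ref{Sec:Lower}.

\section{Curves, regions and pieces}
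\label{Sec:Regions}

\subsection{Lengths and weights}
Fix a hyperbolic metric on $S$ with geodesic boundary, and let $\ell$ denote length. We identify each curve with its geodesic representative. So distinct curves $x$ and $y$ cross transversely in exactly $i(x,y)$ points. We take the triangles of $\calT$ to be small and geodesic, with vertices that lie on none of the countably many curves. Every curve is then normal. Let $|\calT|$ be the number of triangles and let $\calT^1$ be the 1-skeleton.

Fix $\kappa\geq 1$ such that $\ell(\calT^1)\leq\kappa$, and such that a geodesic arc $\beta$ transverse to $\calT^1$ meets it at most $\kappa(\ell(\beta)+1)$ times. Then
\begin{equation}
\label{Eq:Weight}
w(x)\leq\kappa(\ell(x)+1) \qquad\text{and}\qquad \ell(x)\leq\kappa\, w(x).
\end{equation}
The following facts are seen by lifting to the universal cover.
\begin{enumerate}
\item[(G1)] A geodesic arc is shortest in its homotopy class relative to its endpoints.
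\item[(G2)] A geodesic arc lying in a disc is no longer than the boundary of that disc.
\end{enumerate}

Boundaries of subsurfaces are piecewise smooth, and in general position with respect to $\calT$ and the finitely many curves under discussion. Regular neighbourhoods $N(\cdot)$ are as thin as we please. We suppress the arbitrarily small changes of length caused by perturbations.

The letter $c$ denotes a constant depending only on $S$, its metric, $\calT$ and $q$. Each lemma in Sections \ref{Sec:Regions} and \ref{Sec:Bundle} holds for all sufficiently large $c$. We fix one value that works for all of them, and that exceeds $35$, $7|\calT|$, $3\kappa$ and $2(q+2)$.

\subsection{Regions and windows}

\begin{definition}
A \emph{region} is a compact connected subsurface $Y$ of the interior of $S$ such that no component of $\partial Y$ bounds a disc in $S$. So when $S$ is closed, $S$ itself is a region. A \emph{window} is either a region with non-empty boundary or, when $S$ is closed, the complement of an open disc containing a vertex of $\calT$.
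\end{definition}

A region is $\pi_1$-injective and satisfies $\chi(Y)\geq\chi(S)$. Hence every window has first Betti number at most $n=2-\chi(S)$. If $Y'\subset Y$ are regions, then $\xi(Y')\leq\xi(Y)$, with equality only when they are isotopic. The smallest values are $\xi=-1$ for an annulus and $\xi=0$ for a pair of pants.

\begin{definition}
Let $Y$ be a region or a window, and let $b$ be a curve. The \emph{pieces} of $b$ in $Y$ are the components of $b\cap Y$. A piece is \emph{inessential} if it is an arc that cuts a disc off $Y$, and is \emph{essential} otherwise. We say that $b$ \emph{cuts} a region $Y$ if it cannot be isotoped off $Y$.
\end{definition}

We do not require $\partial Y$ to be in minimal position with respect to $b$. In fact, superfluous intersections will be useful.

\begin{lemma}
\label{Lem:Trim}
Let $Y$ be a region and let $Z\subset S$ be a finite graph. Let $\beta$ be a geodesic arc in the interior of $Y$ that misses $Z$, with $\ell(\beta)>\ell(\partial Y)+3\ell(Z)$. Let $Y^\circ$ be the component of $Y-\mathrm{int}\,N(Z)$ containing $\beta$. Let $Y'$ be the union of $Y^\circ$ and those of its complementary components that are discs. Then $Y'$ is a region in $Y$, and $\ell(\partial Y')\leq\ell(\partial Y)+3\ell(Z)$. Any curve that meets $Y'$ also meets $Y^\circ$.
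\end{lemma}

\begin{proof}
The stated bound holds for $\partial Y^\circ$, which contains $\partial Y'$. By (G2), no component of $\partial Y^\circ$ bounds a disc containing $Y^\circ$. So $Y'$ is a region. The added discs lie in $Y$, since $Y$ is $\pi_1$-injective. The last assertion holds because no curve lies in a disc.
\end{proof}

We say that $Y'$ is obtained by \emph{trimming $Y$ along $Z$, keeping $\beta$}.

\begin{lemma}
\label{Lem:LongCuts}
If a curve $b$ has a piece $\beta$ in a region $Y$ with $\ell(\beta)>\ell(\partial Y)$, then $b$ cuts $Y$.
\end{lemma}

\begin{proof}
Suppose that $b$ and $\partial Y$ form a bigon whose interior misses both. Isotope $\partial Y$ across it. By (G1), this does not lengthen $\partial Y$. If the bigon lies in $Y$, its side in $b$ is a piece of length at most $\ell(\partial Y)$, and this is the only piece affected. Otherwise $Y$ grows. In both cases $\beta$ stays in $Y$. Repeat until there are no bigons. If $b$ still meets $\partial Y$, then it cuts $Y$ by the bigon criterion \cite[Proposition 1.7]{FM}. Otherwise $b$ lies in $Y$. It is longer than $\partial Y$, so it is not isotopic to a component of $\partial Y$, and again it cuts $Y$.
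\end{proof}

\subsection{Short arcs in a window}
Let $Y$ be a window. Every component of the graph $\calT^1\cap Y$ meets $\partial Y$. So we can delete finitely many short open intervals from this graph, missing the curves under discussion, to leave a forest $F$ in which each component meets $\partial Y$ in exactly one point. We call $F$ a \emph{comb} for $Y$. Let $F'$ be any subforest of $F$ whose components all meet $\partial Y$. Removing $N(F')$ changes $Y$ by an isotopy, and adds at most $3\kappa$ to $\ell(\partial Y)$.

A \emph{cut system} for $Y$ is a collection of disjoint properly embedded arcs that cuts $Y$ into one disc. It has at most $n$ arcs. Any collection of disjoint arcs that cuts $Y$ into discs contains a cut system. There are only finitely many homeomorphism types of pairs consisting of a window and a cut system.

\begin{lemma}
\label{Lem:CutSystem}
Let $Y$ be a window with $\ell(\partial Y)\leq y$, where $y\geq 1$. Then $Y$ has a cut system $\Delta$ with the following property. Any path in $Y$ that has its endpoints on $\partial Y$ and crosses $\Delta$ exactly $j$ times is homotopic, relative to its endpoints, to a path of length at most $c(j+1)y$. If the path is an embedded arc, the homotopy can be taken to be an isotopy.
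\end{lemma}

\begin{proof}
The components of $Y-\calT^1$ are discs, since no component of $\partial Y$ lies in the interior of a triangle. Let $F$ be a comb. The deleted intervals then cut $Y-\mathrm{int}\,N(F)$ into discs, and so they contain a cut system. Extend its arcs disjointly through $N(F)$ to $\partial Y$. This gives a cut system $\Delta$ for $Y$ with arcs of length at most $3\kappa$. Its complementary disc has perimeter at most $y+6n\kappa$.

The given path consists of $j+1$ chords of this disc. Fix a point on the boundary of the disc, and push each chord towards the boundary arc that joins its endpoints and avoids this point. Disjoint chords can be kept disjoint in this process.
\end{proof}

Pairs of pants have too few mapping classes for our purposes. The next lemma allows us to avoid them.

\begin{lemma}
\label{Lem:Pants}
Let the region $Y$ be a pair of pants with $\ell(\partial Y)\leq y$, where $y\geq 1$. Suppose that a curve $b$ has a piece $\beta$ in $Y$ of length at least $cy$. Then there is an annular region with boundary of length at most $cy$, in which $b$ has a piece of length at least $\ell(\beta)/3$.
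\end{lemma}

\begin{proof}
Since $\ell(\beta)>y$, the piece $\beta$ is an essential arc. If it joins two components of $\partial Y$, let $\alpha$ be an essential arc from the third component to itself. If both its endpoints lie on one component, let $\alpha$ join the other two. In either case, $\alpha$ can be isotoped to meet $\beta$ once.

A pair of pants has only six isotopy classes of essential arcs. So by Lemma \ref{Lem:CutSystem}, we may choose $\alpha$ with length at most a constant multiple of $y$. Remove the bigons between $\alpha$ and $\beta$ by rerouting $\alpha$ alongside $\beta$. By (G1), this does not lengthen $\alpha$. There are no half-bigons, because the two arcs end on different components of $\partial Y$. So now they meet once. Trim $Y$ along $\alpha$, keeping a subarc of $\beta$ of length $\ell(\beta)/3$. The result is an annulus.
\end{proof}

\section{The parallelity bundle of a curve}
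\label{Sec:Bundle}

\subsection{Long and short strips}
A curve $b$ divides the triangles of $\calT$ into convex \emph{cells}. As in \cite[Section 4]{Lackenby}, we separate these into two kinds.

\begin{definition}
A \emph{parallelity cell} is a quadrilateral lying between two adjacent normal arcs of $b$ of the same type. The remaining cells are \emph{gut cells}. Gluing the parallelity cells along their sides in $\calT^1$ gives the \emph{parallelity bundle} of $b$. We call its components \emph{strips}.
\end{definition}

No strip is an annulus or a M\"obius band, as $S$ is orientable and is not a torus. So each strip is a rectangle, with two \emph{sides} in $b$ and two \emph{ends} in $\calT^1$. Each end is also a side of a gut cell. A triangle contains at most four gut cells, and each of these has at most three sides in $\calT^1$. Hence
\begin{equation}
\label{Eq:Strips}
\text{every curve has at most $6|\calT|$ strips.}
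\end{equation}
The \emph{length} of a strip is the least length of a path in it that joins its two ends.

\begin{definition}
A curve $b$ \emph{blocks} a subsurface $Y$ \emph{at scale $R$} if every loop in $Y-b$ that is homotopically non-trivial in $S$ has length at least $R$.
\end{definition}

Note that $b$ then also blocks every subsurface of $Y$ at scale $R$.

\begin{lemma}
\label{Lem:Gap}
Let $1\leq u<R$, and suppose that no strip of $b$ has length strictly between $u$ and $R$. Then there is a graph $Z_b\subset S$ of length at most $cu$ with the following properties.
\begin{enumerate}
\item Let $\beta$ be a subarc of a curve, with $cu\leq\ell(\beta)<R$. Suppose that $\beta$ is either contained in $b$ or disjoint from $b$. Then $\beta$ has a subarc of length $\ell(\beta)/c$ that misses $Z_b$.
\item Let $Y^\circ$ be a connected subsurface that misses $Z_b$ and meets $b$. Let $Y'$ be the union of $Y^\circ$ and its complementary discs. Then $b$ blocks $Y'$ at scale $R$.
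\end{enumerate}
\end{lemma}

\begin{proof}
Call a strip \emph{short} if its length is at most $u$, and \emph{long} otherwise. Let $X$ be the union of the closed gut cells and the closed short strips. Let $Z_b$ be the union of $b\cap X$ and the ends of the long strips. It contains the frontier of $X$.

By (G1), a side of a short strip has length at most $u+2\kappa$. The sides of the gut cells have length at most $\kappa$. So (\ref{Eq:Strips}) bounds $\ell(Z_b)$ by a constant multiple of $u$. Also, $Z_b\cap b$ is a union of at most $24|\calT|$ subarcs of $b$. This proves (1) when $\beta\subset b$.

Suppose that $\beta$ is disjoint from $b$. It then meets $Z_b$ only at the ends of long strips. Since cells are convex, once $\beta$ has entered a strip it can leave only through the opposite end. As $\ell(\beta)<R$, it cannot run the whole way through a long strip. So it meets $Z_b$ at most twice, and (1) follows.

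For (2), note that $Y^\circ$ misses the frontier of $X$ and contains a point of $b-X$. So it is disjoint from $X$. Let $\gamma$ be a loop in $Y'-b$ of length less than $R$. If $\gamma$ misses $X$, it lies in one strip and is homotopically trivial. Otherwise, each excursion of $\gamma$ into a long strip returns to the end where it started. So $\gamma$ is homotopic into a component $X_0$ of $X-b$ that it meets. Now $X_0$ is connected, misses $Y^\circ$ and meets $Y'$. It therefore lies in one of the added discs, and again $\gamma$ is homotopically trivial.
\end{proof}

\subsection{Transferring long pieces}

\begin{lemma}
\label{Lem:Fill}
Let $Y$ be a region or a window, and suppose that $b$ blocks $Y$ at scale $R$. Suppose that $\partial Y$ and every piece of $b$ in $Y$ have length at most $t$, where $(2n+2)t<R$. Then the essential pieces of $b$ are arcs, and they cut $Y$ into discs, each of perimeter at most $(2n+1)t$.
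\end{lemma}

\begin{proof}
If $b$ lay in $Y$, a parallel copy of it would violate the blocking hypothesis. So the pieces are arcs and $Y$ is a window. Cut $Y$ along the essential pieces. For each resulting component $U$, let $\sigma(U)$ be the number of copies of essential pieces in $\partial U$. Then
\[
\sum_U\bigl(\chi(U)-\sigma(U)/2\bigr)=\chi(Y)\geq 1-n.
\]
No term is positive, since $\sigma(U)\geq 2$ when $U$ is a disc. Hence $\sigma(U)\leq 2n$, and so $\ell(\partial U)\leq(2n+1)t$.

Suppose that $U$ is not a disc. Remove from $U$ the discs cut off by the inessential pieces. By (G1), this does not lengthen its boundary. Pushing a boundary component inwards, we obtain a simple loop $\gamma$ in $Y-b$ that has length less than $R$ and is homotopically non-trivial in $Y$. If $Y$ is a region, then $\gamma$ is non-trivial in $S$, contradicting the blocking hypothesis. If $Y$ is the complement of a disc $E$, then $\gamma$ can be trivial in $S$ only by bounding a disc that contains $E$. But $b$ meets $E$ and misses $\gamma$, so $b$ would then lie in a disc. This is impossible.
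\end{proof}

We say that two curves are \emph{neighbours} if their intersection number is at most $q$.

\begin{lemma}
\label{Lem:Transfer}
Let $Y$ be a region or a window, and suppose that $b$ blocks $Y$ at scale $R$. Suppose that a neighbour $b'$ of $b$ has a piece in $Y$ of length at least $L$, where $c\,\ell(\partial Y)\leq L\leq R$. Then $b$ has a piece in $Y$ of length at least $L/c$.
\end{lemma}

\begin{proof}
We may assume that $b'\neq b$ and that $c>(2n+2)(q+2)$. The piece of $b'$ has a subarc of length $L/(q+2)$ that misses $b$. If the conclusion fails, then Lemma \ref{Lem:Fill} applies with $t=L/c$. This subarc then lies in a disc of perimeter at most $(2n+1)L/c$, contradicting (G2).
\end{proof}

\section{Subsurfaces filled by long pieces}
\label{Sec:Filled}

A sequence $b_1,\dots,b_m$ of distinct curves is a \emph{connected family} if each $b_j$ with $j>1$ is a neighbour of an earlier term. We now show that a very long piece of $b_1$ either persists in a simpler region, or forces the whole family to fill the region with long pieces.

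\begin{proposition}
\label{Prop:Main}
Let $Y$ be a region with $\ell(\partial Y)\leq y$, where $y\geq 1$. Let $b_1,\dots,b_m$ be a connected family of curves that cut $Y$, with $m\leq M$. Let $G\geq 1$ and set $\Gamma=G^2c^{10M^2}$. Suppose that $b_1$ has a piece in $Y$ of length at least $y\,\Gamma^{cM}$. Then, for some $y'\geq y$, one of the following holds.
\begin{enumerate}
\item There is a region $Y'$ with $\xi(Y')<\xi(Y)$ and $\ell(\partial Y')\leq y'$, in which $b_1$ has a piece of length at least $Gy'$.
\item There is a window $Y^*\subset Y$ with $\ell(\partial Y^*)\leq y'$, which is isotopic to $Y$ if $Y$ has boundary, and is the complement of a disc if $Y$ is closed. For each $j$, the essential pieces of $b_j$ in $Y^*$ are arcs that cut $Y^*$ into discs, and they all have length at least $Gy'$.
\end{enumerate}
\end{proposition}

\begin{proof}
By (\ref{Eq:Strips}), the curves have at most $6|\calT|M$ strips in total. So for some integer $k$ with $0\leq k\leq 6|\calT|M$, no strip has length strictly between
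\[
u=y\,\Gamma^k \qquad\text{and}\qquad R=\Gamma u.
\]
Note that $b_1$ has a piece of length at least $R$. Let $Z_j$ be the graph that Lemma \ref{Lem:Gap} provides for $b_j$. Blocking will always be at scale $R$. Set
\[
z=5Mcu,\qquad \lambda=R/c^{5M^2},\qquad L_j=R/c^{\,j(M+1)+1},\qquad t=L_m.
\]
Our choice of $\Gamma$ gives $\lambda\geq 7cG^2z$. Every region or window below has boundary of length at most $7Gz$. Every lower bound that we use for the length of an arc lies between $\lambda$ and $R/c$. So the numerical hypotheses of Lemmas \ref{Lem:Trim}, \ref{Lem:Gap} and \ref{Lem:Transfer} will always hold.

\medskip
\emph{Step 1: making each curve block.}
Either we reach conclusion (1), or we construct regions $Y=Y_0\supset Y_1\supset\dots\supset Y_m$, all isotopic to $Y$, such that $\ell(\partial Y_j)\leq y+3jcu$, and such that each of $b_1,\dots,b_j$ blocks $Y_j$ and has a piece in $Y_j$ of length at least $L_j$.

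Suppose that $Y_{j-1}$ has been constructed. If $j=1$, set $i=1$. Otherwise choose $i<j$ so that $b_i$ is a neighbour of $b_j$. The curve $b_i$ has a piece of length at least $L_{j-1}$ in $Y_{j-1}$. So it has a subarc of length $L_{j-1}/c$ in the interior of $Y_{j-1}$, which we may take to be disjoint from $b_j$ if $j>1$. By Lemma \ref{Lem:Gap}(1), this has a subarc $\beta$ of length $L_{j-1}/c^2$ that misses $Z_j$. Let $Y_j$ be obtained by trimming $Y_{j-1}$ along $Z_j$, keeping $\beta$.

The curves $b_1,\dots,b_{j-1}$ still block $Y_j$. Each is joined to $b_i$ by a sequence of at most $M-1$ steps between neighbours among these curves. Applying Lemma \ref{Lem:Transfer} at each step, we find that each has a piece in $Y_j$ of length at least $L_{j-1}/c^{M+1}=L_j$. In particular, $b_1$ has such a piece, and this is also true when $j=1$. If $\xi(Y_j)<\xi(Y)$, then (1) holds with $y'=z$.

Otherwise $Y_j$ is isotopic to $Y$. Since $b_j$ cuts $Y$, it meets $Y_j$. It therefore meets the subsurface $Y^\circ$ of Lemma \ref{Lem:Trim}, which misses $Z_j$. By Lemma \ref{Lem:Gap}(2), $b_j$ blocks $Y_j$. By Lemma \ref{Lem:Transfer}, it too has a piece of length at least $L_j$. This completes the induction.

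\medskip
\emph{Step 2: making each curve fill.}
If $Y_m$ is closed, remove a small disc around a vertex of $\calT$. We now have a window in which the longest piece of the family has length at least $t$. Choose a comb for this window. Grow it from the boundary, so that it absorbs its points of intersection with the curves one at a time, and at each stage remove a regular neighbourhood of the part grown so far.

Each stage cuts each curve at most once. So the length of the longest piece drops by a factor of less than $3$. At the last stage, every piece lies in a triangle and has length at most $\kappa<t$. Let $Y^*$ be the window at the first stage where every piece has length at most $t$. Then some piece has length at least $t/3$, and
\[
\ell(\partial Y^*)\leq y+3Mcu+c\leq z.
\]
Every $b_j$ blocks $Y^*$. By Lemma \ref{Lem:Fill}, its essential pieces are arcs that cut $Y^*$ into discs. By repeated use of Lemma \ref{Lem:Transfer}, it has a piece in $Y^*$ of length at least $t/c^M$.

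\medskip
\emph{Step 3: short essential pieces.}
If all the essential pieces have length at least $Gz$, then (2) holds with $y'=z$. So suppose that some $b_j$ has an essential piece $\alpha$ of length less than $Gz$. The long piece of $b_j$ is different from $\alpha$, and hence disjoint from it. Let $\beta$ be a subarc of length $t/c^{M+1}$ in the interior of the long piece. Trim $Y_m$ along $\partial Y^*\cup\alpha$, keeping $\beta$. The resulting region $Y'$ has $\ell(\partial Y')\leq 7Gz$. It lies in $Y_m$, so every curve of the family blocks it. By Lemma \ref{Lem:Transfer}, $b_1$ has a piece in $Y'$ of length at least $t/c^{2M}\geq\lambda\geq G\cdot 7Gz$.

It remains to check that $Y'$ is not isotopic to $Y$. It is obtained from a component of $Y^*$ cut along the essential arc $\alpha$, possibly by adding discs. If $Y$ has boundary, this gives $\chi(Y')>\chi(Y^*)=\chi(Y)$. If $Y$ is closed, then the union of $\alpha$ and the disc $S-Y^*$ contains a loop that is non-trivial in $S$, since $\alpha$ is essential in $Y^*$. This loop cannot lie in an added disc, so $Y'\neq S$. Thus (1) holds with $y'=7Gz$.
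\end{proof}

\section{Regluing along a subsurface}
\label{Sec:Reglue}

In this section, we prove Theorem \ref{Thm:Light}.

\subsection{Domains}

\begin{definition}
A \emph{domain} is a region $Y$ that is cut by some curve and is not a pair of pants. Let $H_Y$ be the group of mapping classes of $S$ that have a representative supported in $Y$. Form a graph whose vertices are the curves that cut $Y$, with edges joining neighbours. Let $\delta_Y$ be its path metric, which is allowed to take the value $\infty$.
\end{definition}

The group $H_Y$ preserves $\delta_Y$, and it fixes every curve that does not cut $Y$.

For curves $x$ and $x'$ that cut $Y$, let $d_Y(x,x')$ be their subsurface projection distance, as defined by Masur and Minsky \cite[Section 2]{MM2}. It satisfies the triangle inequality. We need the following standard facts from \cite{MM1,MM2}.
\begin{enumerate}
\item[(P1)] The distance $d_Y(x,x')$ is bounded above by a function of $i(x,x')$ that does not depend on $Y$.
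\item[(P2)] Let $\psi\in H_Y$ be pseudo-Anosov on $Y$, or the Dehn twist about its core if $Y$ is an annulus. Then there is $\tau>0$, depending only on the homeomorphism type of $(Y,\psi|_Y)$, such that $d_Y(x,\psi^kx)\geq\tau|k|$ for every $x$ that cuts $Y$ and every integer $k$.
\item[(P3)] There is a constant $M_0$ such that if $Y$ is a proper domain, and every vertex of a geodesic in $\calC(S)$ from $x$ to $x'$ cuts $Y$, then $d_Y(x,x')\leq M_0$.
\end{enumerate}
The last of these is the bounded geodesic image theorem \cite[Theorem 3.1]{MM2}, and we use it only in Section \ref{Sec:Lower}. By (P1), $d_Y$ is at most a constant multiple of $\delta_Y+1$. Combining this with (P2) and the triangle inequality gives the following.

\begin{lemma}
\label{Lem:FewPowers}
Let $\psi$ be as in (P2), let $x$ and $x'$ cut $Y$, and let $D\geq 1$. Then $\delta_Y(\psi^kx,x')\leq D$ for at most $K_0D$ integers $k$, where $K_0$ depends only on $\tau$, $S$ and $q$.
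\end{lemma}

\subsection{Regluing preserves formulas}

\begin{definition}
Let $Y$ be a domain and let $D\geq 1$. Two tuples of curves $\bar a=(a_1,\dots,a_s)$ and $\bar a'=(a_1',\dots,a_s')$ are \emph{$D$-related over $Y$} if there are $h_1,\dots,h_s\in H_Y$ with $a_i'=h_ia_i$, such that the following holds. Whenever $a_i$ and $a_j$ both cut $Y$ and
\[
\min\{\delta_Y(a_i,a_j),\,\delta_Y(a_i',a_j')\}\leq D,
\]
we have $h_i=h_j$.
\end{definition}

This relation is symmetric.

\begin{lemma}
\label{Lem:Reglue}
Let $\theta$ be a prenex formula of $\calL_q$ with reach $D$. If $\bar a$ and $\bar a'$ are $D$-related over a domain $Y$, then $\theta(\bar a)$ and $\theta(\bar a')$ are equivalent.
\end{lemma}

\begin{proof}
We use induction on the number of blocks. First consider an atomic formula in $a_i$ and $a_j$. If $i(a_i,a_j)$ and $i(a_i',a_j')$ both exceed $q$, it is false for both tuples. Otherwise, we claim that a single mapping class takes $(a_i,a_j)$ to $(a_i',a_j')$. If one of the two curves does not cut $Y$, this is because $H_Y$ fixes that curve. If both cut $Y$, it is because $h_i=h_j$. This deals with quantifier-free formulas.

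For the inductive step, we may negate $\theta$ if necessary, and so assume that it is $\exists\bar x\,\theta'$. Here $\bar x$ has $m$ entries, $\theta'$ has reach $D'$ and $D=(m+1)D'$. By symmetry, it suffices to find, for each tuple of curves $\bar x$, a tuple $\bar x'$ such that $(\bar a,\bar x)$ and $(\bar a',\bar x')$ are $D'$-related over $Y$.

Call the entries of $\bar a$ \emph{old} and those of $\bar x$ \emph{new}. New entries that do not cut $Y$ are assigned the identity. Form a graph on the entries that cut $Y$, joining two of them when their $\delta_Y$-distance is at most $D'$. Along a simple path in this graph, successive old entries are at distance at most $(m+1)D'=D$. So all the old entries in a component have the same element of $H_Y$. Assign this element to the new entries of that component. Then treat the components without old entries one at a time. Assign to each a power of a fixed $\psi$ as in (P2), chosen so that its image has distance more than $D'$ from all the images defined so far. This is possible by Lemma \ref{Lem:FewPowers}.

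Entries at distance at most $D'$ lie in the same component, and so they are assigned the same element. Now suppose that the images of two entries in different components have distance at most $D'$. By construction, both components contain old entries. Let them contain $m_1$ and $m_2$ new entries. The two images are then within $m_1D'$ and $m_2D'$ of the images $a_i'$ and $a_j'$ of old entries in the respective components. So $\delta_Y(a_i',a_j')\leq(m_1+m_2+1)D'\leq D$. Hence $h_i=h_j$, and the two components are assigned the same element, as required.
\end{proof}

\subsection{Regluing shortens curves}
We use the following theorem of Matou\v{s}ek, Sedgwick, Tancer and Wagner \cite{MSTW}. Given two systems of disjoint properly embedded arcs in a compact surface, each with at most $n$ arcs, there is a homeomorphism that fixes the boundary pointwise and takes the second system to one that crosses the first $O(n^4)$ times.

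\begin{lemma}
\label{Lem:Shorten}
There is a constant $K\geq 2$ with the following property. Suppose that $Y$ is a domain, and that conclusion (2) of Proposition \ref{Prop:Main} holds with $G\geq K^{M^2}$. Let $D\geq 1$, and let $E$ be a set of curves that cut $Y$, with $|E|\,D\leq M$. Then there is $h\in H_Y$ such that, for all $j$ and all $e\in E$,
\[
\ell(hb_j)<\ell(b_j) \qquad\text{and}\qquad \delta_Y(hb_j,e)>D.
\]
\end{lemma}

\begin{proof}
Let $\Delta$ be the cut system for $Y^*$ given by Lemma \ref{Lem:CutSystem}. For a path $\alpha$ in $Y^*$ with endpoints on $\partial Y^*$, let $|\alpha|$ be one more than the least number of crossings with $\Delta$ among the paths in $Y^*$ homotopic to $\alpha$ relative to its endpoints. Below, $K_1,K_2,\dots$ are constants depending only on $S$ and $q$.

For each $j$, choose a cut system $\Delta_j$ consisting of essential pieces of $b_j$. By the theorem just quoted, there is a homeomorphism $\phi$ of $Y^*$, fixing $\partial Y^*$, such that $|\phi(\alpha)|\leq K_1$ for every arc $\alpha$ of $\Delta_1$.

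Suppose that $|\phi(\cdot)|\leq N$ on the arcs of $\Delta_i$, and let $\alpha$ be a piece of $b_i$ or of a neighbour $b_j$. Then $\alpha$ belongs to $\Delta_i$ or crosses it at most $q$ times. Slide these crossings along $\Delta_i$ to $\partial Y^*$. We see that $\alpha$ is homotopic to a concatenation of at most $q+1$ paths, each running at most once around the boundary of the disc complementary to $\Delta_i$. Each such path consists of at most $2n$ arcs of $\Delta_i$ together with arcs of $\partial Y^*$. The latter are fixed by $\phi$, and contain at most $2n$ endpoints of $\Delta$. So $|\phi(\alpha)|\leq K_2N$. Since the family is connected, induction gives
\[
|\phi(\alpha)|\leq K_1K_2^{M}\qquad\text{for every piece $\alpha$ of every $b_j$.}
\]

Next choose a homeomorphism $\psi$ of $Y^*$ that fixes $\partial Y^*$, and whose extension to $S$ by the identity is as in (P2). We make this choice once for each homeomorphism type of $(Y^*,\Delta)$, and for each of the two kinds of window. There are finitely many cases. So the constant $K_0$ in Lemma \ref{Lem:FewPowers} is uniformly bounded. The number of crossings between $\psi^{-1}(\Delta)$ and $\Delta$ is also uniformly bounded, and hence $|\psi(\alpha)|\leq K_3|\alpha|$ for every path $\alpha$ as above.

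By Lemma \ref{Lem:FewPowers}, at most $K_0D\cdot M|E|\leq K_0M^2$ integers $k$ satisfy $\delta_Y(\psi^k\phi\, b_j,e)\leq D$ for some $j$ and $e$. Choose any other $k$ with $0\leq k\leq K_0M^2$, and let $h=\psi^k\phi$. By Lemma \ref{Lem:CutSystem}, the image under $h$ of any piece is homotopic, relative to its endpoints, to a path of length at most
\[
c\,K_1K_2^{M}K_3^{K_0M^2}\,y'<K^{M^2}y'\leq Gy',
\]
provided that $K$ is large enough. So every essential piece becomes shorter. An inessential piece is homotopic into $\partial Y^*$, and so its homotopy class is unchanged. The part of $b_j$ outside $Y^*$ is fixed. As $b_j$ has at least one essential piece, $hb_j$ is homotopic to a loop shorter than $b_j$.
\end{proof}

\begin{named}{Theorem \ref{Thm:Light}}[{\sc Light solutions}]
There is a constant $C$ with the following property. Let $\theta(\bar a,\bar x)$ be a prenex formula of $\calL_q$ with $s$ free variables and reach $D$. Fix curves $\bar a$ of weight at most $W$, where $W\geq 1$. If $\theta(\bar a,\bar x)$ holds for some tuple of curves $\bar x$, then it holds for one whose entries have weight at most $W\cdot 2^{C(sD)^{\xi(S)+4}}$.
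\end{named}

\begin{proof}
Only finitely many curves have length below any given bound. So we may choose a solution $\bar x$ of least total length. Let $S_0$ be the region obtained from $S$ by removing a thin collar of $\partial S$ that misses all the curves. Let $y$ be the maximum of $1$, $\ell(\partial S_0)$ and the lengths of the entries of $\bar a$. Set $M=sD$, and define an increasing sequence by
\[
G_{-2}=K^{M^2},\qquad G_k=\bigl(G_{k-1}^2\,c^{10M^2}\bigr)^{cM}\quad\text{for } -1\leq k\leq\xi(S).
\]
Then $\log G_{\xi(S)}=O(M^{\xi(S)+4})$. By (\ref{Eq:Weight}), it suffices to show that every entry of $\bar x$ has length less than $y\,G_{\xi(S)}$. Suppose, for a contradiction, that some entry $x$ is at least this long.

Call a region $Y$ \emph{deep} if there is $y_Y\geq y$ such that $\ell(\partial Y)\leq y_Y$ and $x$ has a piece in $Y$ of length at least $y_Y\,G_{\xi(Y)}$. Then $S_0$ is deep. Choose a deep region $Y$ with $\xi(Y)$ least. By Lemma \ref{Lem:LongCuts}, $x$ cuts $Y$. By Lemma \ref{Lem:Pants} and the inequality $G_0\geq 3cG_{-1}$, the region $Y$ is not a pair of pants. So it is a domain.

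Consider the entries of $(\bar a,\bar x)$ that cut $Y$, and join two of them when their $\delta_Y$-distance is at most $D$. Let $B$ be the component containing $x$, and let $E$ be the set of the other entries that cut $Y$. Replace each edge of a spanning tree for $B$ by a path of at most $D$ steps between neighbours that cut $Y$. This extends $B$ to a connected family $b_1=x,b_2,\dots,b_m$ of curves that cut $Y$, with $m\leq 1+(s-1)D\leq M$.

Apply Proposition \ref{Prop:Main} with $y_Y$ in place of $y$, and with $G=G_{\xi(Y)-1}$. Conclusion (1) would give a deep region of smaller complexity. So conclusion (2) holds. In particular, every $b_j$ has length greater than $y$, and so $B$ contains no entry of $\bar a$.

Let $h$ be given by Lemma \ref{Lem:Shorten}. Apply $h$ to the entries in $B$, and leave all other entries alone. The result is a tuple $(\bar a,\bar x')$ of smaller total length. Both $B$ and $hB$ have $\delta_Y$-distance more than $D$ from $E$. So $(\bar a,\bar x)$ and $(\bar a,\bar x')$ are $D$-related over $Y$. By Lemma \ref{Lem:Reglue}, $\theta(\bar a,\bar x')$ holds. This contradicts the choice of $\bar x$.
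\end{proof}

\section{The decision procedure}
\label{Sec:Algorithm}

We use three algorithms for normal 1-manifolds in a triangulated compact orientable surface. Each runs in time polynomial in the number of triangles and the logarithms of the weights. The first, due to Agol, Hass and Thurston \cite[Corollary 13]{AHT}, counts components. The other two, due to Lackenby \cite[Theorems 1.1 and 1.2]{Lackenby}, compute the geometric intersection number of two normal 1-manifolds, and decide whether two essential ones are isotopic.

These evaluate the atomic formulas of $\calL_q$ in polynomial time. They also decide in polynomial time whether a vector of normal coordinates represents a curve in our sense. Indeed, fix a finite set of curves that fills $S$. A connected closed normal 1-manifold is essential and non-peripheral exactly when it has positive intersection number with one of them.

\begin{proof}[Proof of Theorem \ref{Thm:Decide} and of the upper bounds in Theorem \ref{Thm:Complexity}]
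Put the formula $\theta$ in prenex form, which takes polynomial time. Suppose that it has $s$ variables in total, of which $r$ are quantified, in $j$ blocks. Its reach $D$ satisfies
\[
D\leq\min\{2^r,(s+1)^j\}.
\]
Let $W\geq 1$ bound the weights of the input curves. Taking $C$ to be an integer, set
\[
W_t=W\cdot 2^{\,tC(sD)^{\xi(S)+4}}\qquad\text{for } 0\leq t\leq j.
\]

We claim that the truth value of $\theta$ is unchanged if, for every $t$, the variables in the $t$th block range only over curves of weight at most $W_t$. Suppose that the free variables and the variables of the earlier blocks have been given values of weight at most $W_{t-1}$. Apply Theorem \ref{Thm:Light} to the part of the formula after the $t$th block, or to its negation if that block is universal. This shows that the $t$th block may be restricted. The claim follows by downward induction on $t$.

An alternating machine now works through the blocks. For each variable in the $t$th block, it chooses, existentially or universally, a vector of normal coordinates of weight at most $W_t$. A vector that does not represent a curve is replaced by a fixed curve of least weight. The machine then evaluates the quantifier-free part. It uses $j$ phases of choices, and its running time is polynomial in $D$ and the size of the input.

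Since $D\leq 2^r$, the problem lies in $\AEXP$, and in particular it is decidable. When $j$ is fixed, $D$ is polynomial in $s$, and so the problem lies in $\Sigma_j^{\mathrm{P}}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:NP}]
That a given graph is an induced subgraph of $\calC(S)$ is an existential sentence of $\calL_0$ of polynomial size. This gives (1).

A pants decomposition is a tuple of $\xi(S)$ distinct disjoint curves, up to permutation. Suppose that two of them differ only in that $x$ is replaced by $x'$. These two curves lie in a one-holed torus or a four-holed sphere complementary to the other curves. The decompositions are adjacent in the pants graph when $i(x,x')=1$ in the first case, and when $i(x,x')=2$ in the second.

In a four-holed sphere, no two curves meet once, and any two that meet twice both meet some third curve twice. In a one-holed torus, no three curves pairwise meet twice. For we may take their slopes to be $(1,0)$, $(a,2)$ and $(b,2)$ with $a$ and $b$ odd, and then the last two have intersection number divisible by $4$. So adjacency is equivalent to the following condition: either $i(x,x')=1$, or $i(x,x')=2$ and there is a curve that meets each of $x$ and $x'$ twice and is disjoint from the other pants curves.

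This is an existential formula of $\calL_2$. Hence having distance at most $k$ is expressed by an existential formula of size polynomial in $k$, which gives (2). In the same way, every first-order sentence about the pants graph translates into a sentence of $\calL_2$.
\end{proof}

\section{Lower bounds}
\label{Sec:Lower}

A propositional variable can be simulated by a pair of variables $x$ and $x'$ ranging over curves, with truth value $x=x'$. This preserves the blocks of a quantified Boolean formula, and so it proves the hardness in Theorem \ref{Thm:Complexity}(2). For part (1), we show that a pair of curves can store a Boolean function of many variables. Assume from now on that $\xi(S)\geq 2$, and let $d$ denote distance in $\calC(S)$.

\subsection{Storing a string along a geodesic}
For vertices $u$ and $u'$ adjacent to $v$ in $\calC(S)$, let $\angle(u,v,u')$ be their distance in the graph $\calC(S)-v$. The following construction uses (P3) to force geodesics through chosen vertices, as in the work of Ido, Jang and Kobayashi \cite{IJK}.

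\begin{lemma}
\label{Lem:Store}
There is a constant $A$ with the following property. For every string $\varepsilon_1\cdots\varepsilon_T$ of zeros and ones, there is a path $v_0,\dots,v_{T+1}$ in $\calC(S)$ that is the unique geodesic between its endpoints, and such that $\angle(v_{k-1},v_k,v_{k+1})\leq A$ exactly when $\varepsilon_k=1$.
\end{lemma}

\begin{proof}
Call a curve $v$ \emph{special} if it is non-separating or, when $S$ is planar, if it cuts off a pair of pants. Let $Y_v$ be the complementary component of $v$ that is not a pair of pants. This is a domain, and every curve other than $v$ cuts it. As $\xi(S)\geq 2$, there is an edge $e$ of $\calC(S)$ with both endpoints special.

Let $v$ be special. We first check that $\angle(u,v,u')$ is always finite. If $\xi(S)\geq 3$, the link of $v$ is the curve graph of $Y_v$, which is connected. If $S$ is a five-holed sphere, the link is the vertex set of the Farey graph of $Y_v$. This graph is connected, and any two of its adjacent vertices lie together with $v$ in a pentagon of $\calC(S)$. The only other case is the two-holed torus, whose curve graph is isomorphic to that of the five-holed sphere \cite{Luo}. On the other hand, by (P1), $\angle(u,v,u')$ is large whenever $d_{Y_v}(u,u')$ is large.

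For each of the two orderings $(u,v)$ of the endpoints of $e$, use (P2) to choose $h_1\in H_{Y_v}$ with $d_{Y_v}(u,h_1u)>2M_0$. Let $A$ be the larger of the two values of $\angle(u,v,h_1u)$. Then, for each ordering, choose $h_0\in H_{Y_v}$ with $d_{Y_v}(u,h_0u)>2M_0$ and $\angle(u,v,h_0u)>A$.

Let $v_0$ and $v_1$ be the endpoints of $e$. Suppose that $(v_{k-1},v_k)=(fu,fv)$, for a mapping class $f$ and an ordering $(u,v)$ of $e$. Set $v_{k+1}=fh_{\varepsilon_k}u$. Then $(v_k,v_{k+1})$ is the image of $(v,u)$ under $fh_{\varepsilon_k}$, so the construction can continue. The angles are as required.

Suppose inductively that $v_0,\dots,v_k$ is the unique geodesic between its endpoints, and write $Y=Y_{v_k}$. Every vertex of the geodesic $v_0,\dots,v_{k-1}$ cuts $Y$, so $d_Y(v_0,v_{k-1})\leq M_0$ by (P3). Hence $d_Y(v_0,v_{k+1})>M_0$. By (P3) again, every geodesic from $v_0$ to $v_{k+1}$ passes through $v_k$. It is therefore $v_0,\dots,v_{k+1}$.
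\end{proof}

\subsection{Reading the string}
A \emph{second-order Boolean formula} is a quantified Boolean formula that may also quantify over functions $f\colon\{0,1\}^m\to\{0,1\}$, for any $m$, and may contain atoms $f(p_1,\dots,p_m)$. Deciding the truth of such sentences is complete for $\AEXP$ under polynomial-time reductions \cite{HKLV}. By introducing further quantified variables, we may assume that the arguments $p_k$ are propositional variables.

\begin{proof}[Proof of the lower bound in Theorem \ref{Thm:Complexity}(1)]
The condition $d(x,x')\leq 2^k$ is expressed by a formula of $\calL_0$ of size polynomial in $k$. This follows from the usual recursion, in which $d(x,x')\leq 2^{k+1}$ is written as
\[
\exists z\,\forall u\,\forall u'\ \Bigl[\bigl((u=x\wedge u'=z)\vee(u=z\wedge u'=x')\bigr)\rightarrow d(u,u')\leq 2^k\Bigr].
\]
Simulate propositional variables by pairs of curves, as above. For truth values $p_1,\dots,p_m$, write $\sigma=\sum_k p_k2^{k-1}$. The condition $d(x,x')\leq\sigma$ is also expressed by a formula of polynomial size. This asserts that there are curves $x=z_0,z_1,\dots,z_m=x'$ such that $z_k=z_{k-1}$ when $p_k=0$, and $d(z_{k-1},z_k)\leq 2^{k-1}$ when $p_k=1$. Negating the $p_k$ gives a formula for $d(x,x')\leq 2^m-1-\sigma$.

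Let $F(a,b;p_1,\dots,p_m)$ assert that there are curves $u$, $v$ and $u'$, with $u$ and $u'$ adjacent to $v$, such that
\[
d(a,u)\leq\sigma,\qquad d(u',b)\leq 2^m-1-\sigma,\qquad \angle(u,v,u')\leq A.
\]
This has polynomial size, as $A$ is a constant. For each pair of curves $(a,b)$, it defines some Boolean function of $p_1,\dots,p_m$.

Conversely, every Boolean function arises in this way. Apply Lemma \ref{Lem:Store} to its table of values, with $T=2^m$, and take $a=v_0$ and $b=v_{T+1}$. Then $d(a,b)=2^m+1$. The conditions on adjacency and distance therefore place $u$, $v$ and $u'$ on the unique geodesic, at positions $\sigma$, $\sigma+1$ and $\sigma+2$. So $F$ holds exactly when $\varepsilon_{\sigma+1}=1$.

Now take a second-order Boolean sentence. Replace each quantifier over a function $f$ by quantifiers of the same kind over two curves $a_f$ and $b_f$. Replace each atom $f(p_1,\dots,p_m)$ by $F(a_f,b_f;p_1,\dots,p_m)$. This produces, in polynomial time, a sentence of $\calL_0$ that holds in $\calC(S)$ if and only if the original sentence is true.
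\end{proof}

\begin{thebibliography}{99}

\bibitem{AHT}
I.~Agol, J.~Hass and W.~Thurston, \emph{The computational complexity of knot genus and spanning area}, Trans. Amer. Math. Soc. \textbf{358} (2006), 3821--3850.

\bibitem{ABG}
T.~Aougab, I.~Biringer and J.~Gaster, \emph{Determining the finite subgraphs of curve graphs}, arXiv:1702.04757.

\bibitem{BellWebb}
M.~Bell and R.~Webb, \emph{Polynomial-time algorithms for the curve graph}, arXiv:1609.09392.

\bibitem{DKN}
V.~Disarlo, T.~Koberda and J.~de la Nuez Gonz\'alez, \emph{The model theory of the curve graph}, arXiv:2008.10490.

\bibitem{FM}
B.~Farb and D.~Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem{FR}
J.~Ferrante and C.~Rackoff, \emph{The computational complexity of logical theories}, Lecture Notes in Mathematics 718, Springer, 1979.

\bibitem{Gaifman}
H.~Gaifman, \emph{On local and non-local properties}, Proceedings of the Herbrand Symposium, North-Holland, 1982, 105--135.

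\bibitem{HKLV}
M.~Hannula, J.~Kontinen, M.~L\"uck and J.~Virtema, \emph{On quantified propositional logics and the exponential time hierarchy}, Proceedings of GandALF 2016, EPTCS \textbf{226}, 198--212.

\bibitem{IJK}
A.~Ido, Y.~Jang and T.~Kobayashi, \emph{Heegaard splittings of distance exactly $n$}, Algebr. Geom. Topol. \textbf{14} (2014), 1395--1411.

\bibitem{Irmer}
I.~Irmer, \emph{Stable lengths on the pants graph are rational}, New York J. Math. \textbf{26} (2020).

\bibitem{Lackenby}
M.~Lackenby, \emph{Some fast algorithms for curves in surfaces}, arXiv:2401.16056.

\bibitem{Leasure}
J.~Leasure, \emph{Geodesics in the complex of curves of a surface}, PhD thesis, University of Texas at Austin, 2002.

\bibitem{Luo}
F.~Luo, \emph{Automorphisms of the complex of curves}, Topology \textbf{39} (2000), 283--298.

\bibitem{MM1}
H.~Masur and Y.~Minsky, \emph{Geometry of the complex of curves I: hyperbolicity}, Invent. Math. \textbf{138} (1999), 103--149.

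\bibitem{MM2}
H.~Masur and Y.~Minsky, \emph{Geometry of the complex of curves II: hierarchical structure}, Geom. Funct. Anal. \textbf{10} (2000), 902--974.

\bibitem{MSTW}
J.~Matou\v{s}ek, E.~Sedgwick, M.~Tancer and U.~Wagner, \emph{Untangling two systems of noncrossing curves}, Israel J. Math. \textbf{212} (2016), 37--79.

\bibitem{MT}
Z.~Mohammadi Khangheshlaghi and K.~Tent, \emph{On the model theory of the Farey graph}, preprint, 2025.

\bibitem{Shackleton}
K.~Shackleton, \emph{Tightness and computing distances in the curve complex}, Geom. Dedicata \textbf{160} (2012), 243--259.

\end{thebibliography}

\end{document}
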